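\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,dsfont}
\usepackage[T1]{fontenc}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathds R}
\newcommand{\I}{\mathds 1}
\newcommand{\E}{\mathds E}
\newcommand{\cE}{\mathscr E}
\newcommand{\cC}{\mathscr C}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator*{\av}{av}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\allowdisplaybreaks
\title[Functional Inequalities for Kac's Dirichlet Forms]{\bfseries Poincar\'e and Logarithmic Sobolev Inequalities for Kac's Nonlocal Dirichlet Forms}
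\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D_N$ be the non-local Dirichlet form of Kac's system of $N$ particles with velocities in $\R^d$ and collision kernel $|v-v_*|^\gamma b(\theta)$, where $-d<\gamma\le2$ and $b$ has a singularity of order $\nu\in(0,2)$. We prove that its spectral gap $\lambda_N$ and its logarithmic Sobolev constant $\rho_N$ satisfy
$$
\lambda_N\asymp N^{\min(\gamma+\nu,0)/2},\qquad \rho_N\asymp N^{\min(\gamma+\nu,2)/2-1}.
$$
Thus Kac's spectral gap conjecture holds for long-range interactions exactly when $\gamma+\nu\ge0$, and a dimension-free logarithmic Sobolev inequality holds exactly when $\gamma+\nu\ge2$. When $\gamma+\nu>0$, and also for hard spheres, the gap on symmetric functions converges to the gap of the linearized Boltzmann operator.

The proofs combine weighted Poincar\'e inequalities for truncated forms, obtained from Lyapunov conditions, with conditioning on the particles in a random order.

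\medskip
\noindent\textbf{Keywords:} Non-local Dirichlet form; weighted Poincar\'e inequality; logarithmic Sobolev inequality; Kac's model; Lyapunov conditions.

\medskip
\noindent\textbf{MSC 2020:} 60J76; 60J46; 82C40; 39B62.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

\subsection{Background for Functional Inequalities of Non-local Dirichlet Forms}
Let $\mu_V(dx)=e^{-V(x)}dx$ be a probability measure on $\R^d$ and let $\alpha\in(0,2)$. Following Mouhot, Russ and Sire \cite{MRS} and Wang and Wang \cite{WW}, Chen and Wang \cite{CW} proved under a decay condition on $e^{-V}$ that
\begin{equation}\label{cw}
\int\big(f-\mu_V(f)\big)^2\frac{e^{V(x)}}{(1+|x|)^{d+\alpha}}\,\mu_V(dx)\le C\iint\frac{(f(y)-f(x))^2}{|y-x|^{d+\alpha}}\,dy\,\mu_V(dx).
\end{equation}
They remove the small jumps, verify a Lyapunov condition for the truncated form, and add a local Poincar\'e inequality. This finds the optimal weight, but gives no useful control of $C$ as the dimension grows. Such control is what one needs for systems of many interacting particles. We obtain it here for the basic jump process of kinetic theory, a field whose connection with \eqref{cw} is discussed in \cite{Gre}.

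Let $d\ge2$, and let $d\sigma$ be the uniform probability on $\mathbb S^{d-1}$. For $v,v_*\in\R^d$ write $u=v-v_*$. A collision with parameter $\sigma\in\mathbb S^{d-1}$ replaces $(v,v_*)$ by
$$
v'=\frac{v+v_*}2+\frac{|u|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|u|}2\sigma .
$$
Let $\theta$ be the angle between $u$ and $\sigma$. Throughout the paper the collision kernel is $B=|u|^\gamma b(\theta)$, where $-d<\gamma\le2$ and $b$ satisfies on $(0,\pi]$ one of the two conditions
\begin{equation}\label{ass}
b(\theta)\asymp\theta^{-(d-1)-\nu}\ \text{ with }\nu\in(0,2);\qquad b(\theta)\asymp1,\ \text{ in which case we put }\nu=0 .
\end{equation}
We set $\kappa:=\gamma+\nu$.

Let $M$ be the standard Gaussian density and $\jp v=(1+|v|^2)^{1/2}$. With the usual notation $g'=g(v')$, $g_*=g(v_*)$, $g'_*=g(v'_*)$, the linearized Boltzmann operator and the generator of a tagged particle have the quadratic forms
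$$
Q^s_B(g)=\frac14\int B\,(g'+g_*'-g-g_*)^2MM_*,\qquad Q^t_B(g)=\frac12\int B\,(g'-g)^2MM_*,
$$
the integrals being taken in $dv\,dv_*\,d\sigma$. Their null spaces in $L^2(M)$ are, respectively, the span of $1,v,|v|^2$ and the constants. Let $\Pi^s,\Pi^t$ be the orthogonal projections onto these spaces. Define the gaps
$$
\Lambda_\circ=\inf\big\{Q^\circ_B(g):\ \|g\|_{L^2(M)}=1,\ \Pi^\circ g=0\big\},\qquad \circ\in\{s,t\}.
$$
The form $Q^s_B$ satisfies an analogue of \eqref{cw} with weight $\jp v^\kappa$, and it has a gap exactly when $\kappa\ge0$. For $\nu>0$ this criterion was conjectured by Mouhot and Strain \cite{MS} and proved by Gressman and Strain \cite{GS}.

The particle system behind these operators was introduced by Kac \cite{Kac}. Its state space is the sphere
$$
\Sigma_N=\Big\{V=(v_1,\dots,v_N)\in(\R^d)^N:\ \sum_iv_i=0,\ \sum_i|v_i|^2=d(N-1)\Big\},
$$
with uniform probability $\mu_N$. Let $V^{ij,\sigma}$ be the result of a collision between $v_i$ and $v_j$. The Dirichlet form is
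$$
D_N(F,F)=\frac1{2(N-1)}\sum_{i<j}\iint\big(F(V^{ij,\sigma})-F(V)\big)^2B(v_i-v_j,\sigma)\,d\sigma\,\mu_N(dV),
$$
defined on all $F\in L^2(\mu_N)$ for which it is finite. Let $\lambda_N$ and $\rho_N$ be the largest constants such that
$$
\lambda_N\Var_{\mu_N}(F)\le D_N(F,F),\qquad\rho_N\Ent_{\mu_N}(F^2)\le D_N(F,F)
$$
for all $F$, where $\Ent_\mu(f)=\mu(f\log f)-\mu(f)\log\mu(f)$. Let $\lambda^s_N$ and $\rho^s_N$ be the same constants for functions invariant under permutations of the particles.

\subsection{Poincar\'e Inequalities for $D_N$: Completion of the Work in \cite{CCL3}}
Kac conjectured, for his one-dimensional model, that the gap stays bounded below as $N\to\infty$. For rates that do not depend on the velocities this was proved by Janvresse \cite{Jan}, and the gap was computed in \cite{CCL1,Mas,CGL}; see also \cite{Cap}. Carlen, Carvalho and Loss \cite{CCL2,CCL3} then treated hard spheres and, more generally, $0\le\gamma\le2$, first in dimension one and then in dimension three.

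Our first result covers all the kernels in \eqref{ass} and identifies the limit.

\begin{theorem}\label{thm1}
$(1)$ There are $c,C>0$, depending only on $d$ and $B$, such that for all $N\ge3$,
$$
cN^{\min(\kappa,0)/2}\le\lambda_N\le\lambda_N^s\le CN^{\min(\kappa,0)/2}.
$$
$(2)$ If $\kappa>0$, then
$$
\lim_{N\to\infty}\lambda_N^s=\Lambda_s,\qquad\lim_{N\to\infty}\lambda_N=\min(\Lambda_s,\Lambda_t).
$$
\end{theorem}

For $d=3$ and $\gamma\ge0$, the lower bound in (1) follows from \cite{CCL3} by discarding the singular part of $b$. This cannot work for $\gamma<0$, because the gap for bounded $b$ is then of order $N^{\gamma/2}$. To our knowledge, (1) is new for soft potentials with $\nu>0$, and (2) is new for $\gamma\ne0$. The inequality $\limsup\lambda_N^s\le\Lambda_s$ is the easy half of (2); compare \cite{CCL2}.

\begin{example}
Let $d=3$.

(1) For hard spheres, $\gamma=1$ and $b$ is constant. Hence $\lambda_N^s$ converges to the gap of the linearized hard sphere operator.

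(2) For a repulsive force $r^{-s}$ with $s>2$, one has $\gamma=\frac{s-5}{s-1}$ and $\nu=\frac2{s-1}$; see \cite{Vil1}. Kac's conjecture therefore holds if and only if $s\ge3$. For $2<s<3$ the gap is of order $N^{(s-3)/(2s-2)}$.
\end{example}

\subsection{Logarithmic Sobolev Inequalities for $D_N$: the Many-body Cercignani Problem}
Since variance behaves badly under tensorization, one also wants relaxation in entropy at a rate independent of $N$. For Kac's one-dimensional model, Villani \cite{Vil2} proved a uniform entropy production inequality when the rates grow quadratically, and one with constant of order $1/N$ when the rates are constant. Einav \cite{Ein1,Ein2} showed that the order $1/N$ is almost optimal. Intermediate rates are studied in \cite{CCE}. All these results concern kernels without angular singularity. For the limiting Boltzmann equation, Desvillettes, Mouhot and Villani \cite{DMV} predicted that singularity can replace growth, with threshold $\gamma+\nu=2$. We prove that this is the exact threshold for the logarithmic Sobolev inequality of the particle system.

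\begin{theorem}\label{thm2}
Let $\nu\in(0,2)$. There are $c,C>0$, depending only on $d$ and $B$, such that for all $N\ge3$,
$$
cN^{\min(\kappa,2)/2-1}\le\rho_N\le\rho^s_N\le CN^{\min(\kappa,2)/2-1}.
$$
\end{theorem}

For instance, Maxwell molecules ($d=3$, $s=5$) have $\rho_N\asymp N^{-3/4}$. The usual consequences of a logarithmic Sobolev inequality give the following.

\begin{corollary}
Let $\nu\in(0,2)$ and $\gamma+\nu\ge2$, and let $P^N_t$ be the semigroup of $D_N$. There is $c>0$ such that, for every $N\ge3$ and every probability density $f$ with respect to $\mu_N$,
$$
\Ent_{\mu_N}(P^N_tf)\le e^{-ct}\Ent_{\mu_N}(f),\qquad t\ge0 .
$$
\end{corollary}

No symmetry, chaoticity or moment bound is assumed on $f$.

\begin{remark}
Some steps of the proofs use compactness, so the constants are not explicit. At $\kappa=0$ we prove a uniform gap but do not identify its limit.
\end{remark}

Section \ref{sec2} introduces truncated forms and treats a fixed number of particles. Section \ref{sec3} proves one-particle inequalities by the scheme of \cite{CW}. Sections \ref{sec4} and \ref{sec5} prove the two theorems. There we reveal the particles one at a time, as in the martingale method of Lu and Yau \cite{LY}, which was used for Kac's model in \cite{Jan}. The error in each step is a two-particle correlation, and these errors form a telescoping sum. For mutual information, this telescoping is the idea behind the pinning lemma of \cite{Mon,RT}. The energy weights in Section \ref{sec4} are related to those in the induction of \cite{CCL2,CCL3}; we choose them to have average exactly one.

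\section{Kac's Dirichlet Forms and Their Truncations}\label{sec2}

Constants $c,C$ depend only on $d$ and $B$ unless a subscript indicates otherwise. The symbol $\av$ denotes the average over a finite index set, and $[n]=\{1,\dots,n\}$. We write
$$
\Delta G=G(v',v_*')-G(v,v_*),\qquad\Delta_{ij}F=F(V^{ij,\sigma})-F(V),
$$
and $(g\oplus h)(v,v_*)=g(v)+h(v_*)$. Integrals with no measure displayed are taken in $dv$, $dv\,dv_*$ or $dv\,dv_*\,d\sigma$.

\subsection{Subsystems and Marginals}
For a set $S$ of at least two particles, with mean velocity $\bar v_S$, define its temperature
$$
T_S=\frac1{2d}\av_{i\ne j\in S}|v_i-v_j|^2=\frac1{d(|S|-1)}\sum_{i\in S}|v_i-\bar v_S|^2 .
$$
On $\Sigma_N$ we have $T_{[N]}=1$. For $2\le n\le|S|$,
\begin{equation}\label{temp}
\av_{S'\subset S,\,|S'|=n}T_{S'}=T_S,\qquad T_{S'}\le\frac{|S|-1}{n-1}T_S\quad(S'\subset S,\ |S'|=n).
\end{equation}
Both $\bar v_S$ and $T_S$ are functions of $V_{S^c}=(v_i)_{i\notin S}$. Given $V_{S^c}$, the \emph{normalized velocities} $(v_i-\bar v_S)/\sqrt{T_S}$, $i\in S$, have law $\mu_{|S|}$. We denote by $\Var_S$ and $\Ent_S$ the conditional variance and entropy given $V_{S^c}$.

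Fix $\beta\in\{0,1\}$. On $\Sigma_n$, $n\ge4$, put $w_i=T_{[n]\setminus\{i\}}^\beta$ and $w_{ij}=T_{[n]\setminus\{i,j\}}^\beta$. By \eqref{temp},
\begin{equation}\label{weights}
\av_iw_i=1,\qquad\av_{j:\,j\ne i}w_{ij}=w_i,\qquad w_{ij}\le\min\Big(\frac{n-1}{n-3},\,2w_i\Big).
\end{equation}
Let $m_1$ be the density of $v_1$ under $w_1\mu_n$, and $m_2$ the density of $(v_1,v_2)$ under $w_{12}\mu_n$. We write $m_1^0$ for $m_1$ with $\beta=0$. The formula for projections of the uniform measure on a sphere gives
\begin{equation}\label{marg}
m_k=c_{k,n}\,z_k^{\,d(n-1-k)/2-1+\beta}\,\I_{\{z_k>0\}},
\end{equation}
where, with $E=d(n-1)$,
\begin{align*}
z_1&=1-\frac{n|v|^2}{(n-1)E}=\frac{n-2}{n-1}T_{[n]\setminus\{1\}},\\
z_2&=1-\frac{|v|^2+|v_*|^2}E-\frac{|v+v_*|^2}{(n-2)E}=\frac{n-3}{n-1}T_{[n]\setminus\{1,2\}}.
\end{align*}
The density $m_2$ is symmetric, has marginal $m_1$, and satisfies $\Delta m_2=0$. The formula for $m_1$ also holds for $n=3$, and $m_1$ is then bounded.

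\begin{lemma}\label{lem:marg}
For large $n$ the following statements hold.

$(1)$ We have $m_k\le CM^{\otimes k}$ and $(m_1^0)^2/m_1\le CM$, and $m_k/M^{\otimes k}\to1$ locally uniformly. Moreover,
$$
c_{1,n}=(2\pi)^{-d/2}+O(1/n),\qquad\int(\sqrt{m_1}-\sqrt M)^2\jp v^2\le Cn^{-2}.
$$

$(2)$ $\int\jp{v_*}^4m_2(v,v_*)\,dv_*\le Cm_1(v)$.

$(3)$ There are $c_n\to1$ and $a\in\R$ such that, in $L^2(m_1\otimes m_1)$,
$$
\frac{m_2}{m_1\otimes m_1}=c_n\Big[1+\frac1n\Big(a|v|^2+a|v_*|^2-v\cdot v_*-\frac{|v|^2|v_*|^2}{2d}\Big)\Big]+O(n^{-2}).
$$
\end{lemma}

\begin{proof}
Put $t=|v|^2$ if $k=1$ and $t=|v|^2+|v_*|^2$ if $k=2$. Since $z_k\le1-t/E$, we have $(z_k)_+^q\le Ce^{-t/2}$ whenever $q=E/2+O(1)$. For $t\le n^{1/4}$, expansion of the logarithm gives constants $a_1,a_2$ such that
\begin{align*}
\log\frac{m_1}{c_{1,n}}&=-\frac t2+\frac1n\Big(a_1t-\frac{t^2}{4d}\Big)+O\Big(\frac{1+t^3}{n^2}\Big),\\
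\log\frac{m_2}{c_{2,n}}&=-\frac t2+\frac1n\Big(a_2t-\frac{t^2}{4d}-\frac{|v+v_*|^2}2\Big)+O\Big(\frac{1+t^3}{n^2}\Big).
\end{align*}
Integrating, we find $c_{k,n}=(2\pi)^{-dk/2}+O(1/n)$, and (1) follows.

Given $v_1$, the other particles have bounded mean velocity and temperature at most $2$. So (2) follows from (1) for $n-1$ particles and from $w_{12}\le2w_1$.

The expansions prove (3) on $\{t\le n^{1/4}\}$. To treat the complement, let $|v_*|\le|v|$ and $z_2>0$. Then $z_2\le z_1(v)$ and $z_2^{3/4}\le1-\frac32|v_*|^2/E\le z_1(v_*)$. Hence
$$
m_2^2/(m_1\otimes m_1)\le Cz_2^{E/8-C}\le Ce^{-t/8},
$$
and the region $\{t>n^{1/4}\}$ contributes $O(n^{-2})$ to the norm.
\end{proof}

\subsection{Truncated Dirichlet Forms}
By a \emph{kernel} we mean a measurable function $k\ge0$ of $|u|$, $\theta$ and $|v|^2+|v_*|^2$. For $F$ on $\Sigma_n$ set
$$
\cE_k(F)=\av_{i\ne j}\iint k(v_i,v_j,\sigma)(\Delta_{ij}F)^2\,d\sigma\,d\mu_n,\qquad\text{so that}\quad D_N(F,F)=\frac N4\cE_B(F).
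$$
The \emph{reversal} $(v,v_*,\sigma)\mapsto(v',v_*',u/|u|)$ is an involution preserving $k\,dv\,dv_*\,d\sigma$. Applied to a pair $(i,j)$, it also preserves $k\,d\mu_n\,d\sigma$. From $F(V)^2\le2(\Delta_{ij}F)^2+2F(V^{ij,\sigma})^2$ we thus get, for every Borel set $U\subset\Sigma_n$,
\begin{equation}\label{lyap}
\begin{split}
\int_UF^2\Big(\int k\,d\sigma\Big)d\mu_n\le{}&2\iint k(\Delta_{ij}F)^2d\sigma\,d\mu_n\\
&+2\int F^2\Big(\int k\,\I_U(V^{ij,\sigma})\,d\sigma\Big)d\mu_n .
\end{split}
\end{equation}
This is the form in which we use Lyapunov conditions. It is effective when jumps leave $U$ much faster than they enter it.

Let $\ell=|v'-v|=|v_*'-v_*|=|u|\sin(\theta/2)$ be the length of a jump. By \eqref{ass},
\begin{equation}\label{levy}
\int b\,\min(1,\ell^2)\,d\sigma\le C|u|^\nu .
\end{equation}
For $r>0$ define the truncated kernel
$$
k_r=\I_{\{|u|\ge4r\}}\frac{\I_{\{r\le\ell\le2r\}}}{\int\I_{\{r\le\ell\le2r\}}\,d\sigma}\quad\text{if }\nu>0,\qquad k_r=\I_{\{|u|\ge4r\}}\quad\text{if }\nu=0.
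$$
The denominator is comparable to $(r/|u|)^{d-1}$. If $K\subset\R^d$ is a ball of radius $s\le r$, then $\{\sigma:v'\in K\}$ has measure at most $C(s/|u|)^{d-1}$. Therefore
\begin{equation}\label{kick}
\begin{gathered}
\int k_r\,d\sigma=\I_{\{|u|\ge4r\}},\qquad k_r\le C(r/|u|)^\nu b,\\
\int k_r\big(\I_K(v')+\I_K(v_*')\big)d\sigma\le Cs/r .
\end{gathered}
\end{equation}
We also use the kernels
\begin{gather*}
B_L=B\,\I_{\{1/L\le\theta\le\pi-1/L,\ |u|\ge1/L,\ |v|^2+|v_*|^2\le L^2\}},\\
\hat B=\min(|u|^2,|u|^{2-\nu})\,b,
\end{gather*}
and we abbreviate $\cE=\cE_{\hat B}$. Since $\gamma\le2$ and $|u|^2\le2dn$ on $\Sigma_n$,
\begin{equation}\label{comp}
\cE(F)\le Cn^{(2-\kappa)_+/2}\cE_B(F).
\end{equation}

The first application of \eqref{lyap} controls pairs with nearly equal velocities. Put
$$
Z(V)=\av_{i\ne j}\log_+\frac1{|v_i-v_j|}.
$$

\begin{lemma}\label{lem:pair}
For all $n\ge3$, $F\in L^2(\mu_n)$ and $0<\delta\le1/16$,
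\begin{equation}\label{pair}
\av_{i\ne j}\int_{\{|v_i-v_j|\le\delta\}}F^2\,d\mu_n\le C\delta^{\nu/2}\cE(F)+C\delta^{1/2}\mu_n(F^2).
\end{equation}
If $\nu>0$, there is $C_0$ independent of $n$ such that
\begin{equation}\label{hardy}
\mu_n(ZF^2)\le C_0\big(\cE(F)+\mu_n(F^2)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $k=|u|^2\I_{\{|u|\ge1\}}k_{\sqrt\delta}$, so that $k\le C\delta^{\nu/2}\hat B$. Apply \eqref{lyap} to the pair $(i,l)$ and the set $U=\{|v_i-v_j|\le\delta\}$. Sum over $l\notin\{i,j\}$ and divide by $n-1$. We have
$$
\av_{l:\,l\ne i}|v_i-v_l|^2=d+\frac n{n-1}|v_i|^2 .
$$
The indices $l$ with $|v_i-v_l|<1$, which on $U$ include $j$, contribute at most $1$ to this average. So the rate on the left of \eqref{lyap} is at least $d-1\ge1$. By \eqref{kick}, the rate in the last term is at most $C\sqrt\delta\jp{v_i}^2$. Averaging over $i\ne j$ gives \eqref{pair}. Integration against $d\delta/\delta$ gives \eqref{hardy}.
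\end{proof}

\subsection{A Fixed Number of Particles}
We shall use Rothaus' lemma \cite[Lemma 5.1.4]{BGL}:
\begin{equation}\label{rot}
\Ent_\mu(F^2)\le\Ent_\mu\big((F-\mu(F))^2\big)+2\Var_\mu(F).
\end{equation}

\begin{proposition}\label{prop:fixed}
Let $n\ge3$. Then $\Var_{\mu_n}(F)\le C_n\cE(F)$. If $\nu>0$, the set $\{F:\cE(F)+\mu_n(F^2)\le1\}$ is relatively compact in $L^2(\mu_n)$, and for $\mu_n(F^2)=1$,
\begin{equation}\label{fixed}
\Ent_{\mu_n}(F^2)\le C_n\min\big\{\cE(F),\ 1+\log(1+\cE(F))\big\}.
\end{equation}
\end{proposition}

\begin{proof}
View $\Sigma_n$ as a sphere in $\R^d\otimes H$, where $H=\{x\in\R^n:\sum x_i=0\}$. Let $G_{ij}\cong SO(d)$ be the group that rotates $v_i-v_j$ and fixes $v_i+v_j$ and the other velocities. Its Lie algebra is $\mathfrak{so}(d)\otimes P_{ij}$, where $P_{ij}$ is the orthogonal projection onto $\R(e_i-e_j)$. The $P_{ij}$ form a basis of the symmetric operators on $H$, and
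$$
[X\otimes P,X\otimes P']=X^2\otimes[P,P'].
$$
The squares of elements of $\mathfrak{so}(d)$ span all symmetric matrices if $d\ge3$, and the scalar matrices if $d=2$. So these Lie algebras and their brackets span the Lie algebra of $G=SO(d(n-1))$ if $d\ge3$, and of $G=U(n-1)$ if $d=2$. In both cases $G$ is compact and transitive on $\Sigma_n$. By the commutator construction in the ball--box theorem \cite[Chapter 2]{Mont}, every $g\in G$ is a product of at most $C_n$ elements $h\in\bigcup G_{ij}$ with $\|h-I\|\le C_n\|g-I\|^{1/2}$.

Let $h\in SO(d)$ with $\|h-I\|\le t\le2$, and let $\varphi\in L^2(\mathbb S^{d-1})$. Then
$$
\int(\varphi\circ h-\varphi)^2d\sigma\le Ct^\nu\iint b\,\big(\varphi(\sigma)-\varphi(\sigma')\big)^2d\sigma\,d\sigma',
$$
with $b$ evaluated at the angle between $\sigma$ and $\sigma'$. To see this, compare $\varphi(\sigma)$ and $\varphi(h\sigma)$ with $\varphi(\sigma')$, and average over $|\sigma'-\sigma|\le t$, or over all $\sigma'$ if $\nu=0$. Use this bound on $\{|v_i-v_j|>\delta\}$ and \eqref{pair} on the complement. For $h\in G_{ij}$ with $\|h-I\|\le t$ we get
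\begin{equation}\label{modulus}
\|F\circ h-F\|_2^2\le C_n\big(t^\nu\delta^{-2}+\delta^{\nu/2}\big)\cE(F)+C_n\delta^{1/2}\|F\|_2^2 .
\end{equation}
Since $2\Var_{\mu_n}(F)=\int_G\|F\circ g-F\|_2^2\,dg$, the Poincar\'e inequality follows on taking $\mu_n(F)=0$ and $\delta$ small.

If $\nu>0$, take $\delta=(t/2)^{\nu/4}/16$ in \eqref{modulus}. For some $s\in(0,1)$ this gives
$$
\|F\circ g-F\|_2^2\le C_n\|g-I\|^{2s}\big(\cE(F)+\|F\|_2^2\big),\qquad g\in G.
$$
Thus the lift of $F$ to $G$ is controlled in the Besov space $B^s_{2,\infty}(G)$, which embeds compactly into $L^q(G)$ for some $q>2$. This proves compactness. The second bound in \eqref{fixed} follows from Jensen's inequality $\Ent(F^2)\le\frac q{q-2}\log\|F\|_q^2$. The first then follows from \eqref{rot} and the Poincar\'e inequality.
\end{proof}

\section{Weighted Poincar\'e Inequalities for Truncated Forms via Lyapunov Conditions}\label{sec3}

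The estimate at infinity rests on the following observation. A fast particle knocks a slow partner out of a fixed ball, and the reverse collision is unlikely.

\begin{lemma}\label{lem:tail}
Let $(m_1,m_2)$ be either $(M,M\otimes M)$ or the densities \eqref{marg} with $n$ large. There is a constant $s\ge1$ such that for $a\in\{0,2\}$, $r\ge s$, $R\ge8r$ and all $g,h$,
\begin{align*}
\int_{\{|v|>R\}}g^2\jp v^am_1\le{}&C\int|u|^ak_r\I_{\{|u|\ge R/2\}}\big(\Delta(g\oplus h)\big)^2m_2\\
&+\frac Cr\int(g^2+h^2)\jp v^am_1 .
\end{align*}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:marg}(2) we can choose $s$ so that $\int_{\{|v_*|\le s\}}m_2\,dv_*\ge m_1/2$. On $U=\{|v|>R,\ |v_*|\le s\}$ we have $|u|\ge|v|/2\ge R/2\ge4r$. Integrate the inequality
$$
g(v)^2\le4\big[(\Delta(g\oplus h))^2+g(v')^2+h(v_*')^2+h(v_*)^2\big]
$$
against $\I_U|u|^ak_rm_2$. The left side is at least $c\int_{\{|v|>R\}}g^2\jp v^am_1$. By reversal and \eqref{kick}, the terms with $g(v')$ and $h(v_*')$ give at most
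$$
4\int(g^2+h_*^2)|u|^ak_r\I_{\{|v_*'|\le s\}}m_2\le\frac Cr\int(g^2+h_*^2)\jp v^a\jp{v_*}^am_2 .
$$
The last term gives at most $CR^{-2}\int h_*^2\jp{v_*}^a\jp v^{a+2}m_2$. We conclude by Lemma \ref{lem:marg}(2).
\end{proof}

Since we do not assume symmetry, we need families $g=(g_1,\dots,g_n)$ of functions in $L^2(M)$. Put $\bar g=\av_ig_i$, $\|g\|^2=\av_i\|g_i\|^2_{L^2(M)}$ and
$$
|\Pi g|^2=\|\Pi^s\bar g\|^2_{L^2(M)}+\av_i\|\Pi^t(g_i-\bar g)\|^2_{L^2(M)}.
$$
Expanding the square gives
\begin{equation}\label{split}
Q_k(g):=\frac1{4n^2}\sum_{i,j}\int k\big(\Delta(g_i\oplus g_j)\big)^2MM_*=Q_k^s(\bar g)+\av_iQ^t_k(g_i-\bar g).
\end{equation}
The next lemma is our local Poincar\'e inequality.

\begin{lemma}\label{lem:local}
For all $R,\eps>0$ there is $L\ge R$, independent of $n$, such that
\begin{equation}\label{local}
\|g\I_{\{|v|\le R\}}\|^2\le A\,Q_{B_L}(g)+\eps\|g\|^2+L|\Pi g|^2
\end{equation}
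for all families $g$, with $A=L$. If $\Lambda_s,\Lambda_t>0$, one can instead take $A=1/\min(\Lambda_s,\Lambda_t)$, and $A=1/\Lambda_s$ for families whose entries are all equal.
\end{lemma}

\begin{proof}
By \eqref{split} it suffices to treat a single function, with $Q=Q^\circ$, $\Pi=\Pi^\circ$ and $\Lambda=\Lambda_\circ$ for $\circ\in\{s,t\}$.

We use the classical splitting of Hilbert and Grad. Put $\omega_J(v)=\iint B_JM_*\,dv_*\,d\sigma$. Then
\begin{equation}\label{grad}
Q_{B_J}(g)=\int\omega_Jg^2M+\text{a compact quadratic form}.
\end{equation}
Indeed, after reversal and symmetry the remaining terms involve $gg_*$, $gg'$ and $gg_*'$. For fixed $v$ and $\sigma$, the maps $v_*\mapsto v'$ and $v_*\mapsto v_*'$ are injective on the support of $B_J$, with Jacobians $2^{-d}(1\mp\cos\theta)\ge c_J$. So these terms have bounded integral kernels on a bounded set.

The functions $\omega_J$ are continuous and increase with $J$. Let $\omega_*=\lim_{J\to\infty}\min_{|v|\le R}\omega_J(v)$. We claim that $\omega_*>0$ and $\omega_*\ge\Lambda$. If $\nu>0$, then $\omega_*=\infty$. If $\nu=0$, then $\omega_J$ converges locally uniformly to a positive continuous function $\omega$, and
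$$
Q_{B-B_J}(g)\le4\int(\omega-\omega_J)g^2M.
$$
Test the definition of $\Lambda$ on $g-\Pi g$, where $g$ runs through unit vectors whose supports shrink to a point $v$. By \eqref{grad}, $\Lambda\le\omega_J(v)+4(\omega-\omega_J)(v)$. Letting $J\to\infty$ proves the claim.

Suppose that \eqref{local} fails for unit vectors $g_L$, with $L\to\infty$. Along a subsequence, $g_L\rightharpoonup g$ weakly and $\|(g_L-g)\I_{\{|v|\le R\}}\|^2\to\eta$. Then $\Pi g=0$ and
$$
\|g\|^2+\eta\ge\eps+\limsup_L A\,Q_{B_L}(g_L).
$$
On the other hand, $Q_{B_L}\ge Q_{B_J}$ for $L\ge J$. Apply \eqref{grad} to $g_L-g$ and then let $J\to\infty$. With the convention $\infty\cdot0=0$, we obtain
$$
\liminf_LQ_{B_L}(g_L)\ge Q_B(g)+\omega_*\eta\ge\Lambda(\|g\|^2+\eta).
$$
For $A=1/\Lambda$ the last two displays contradict each other. For $A=L$ they force $Q_B(g)=0$ and $\eta=0$. Hence $g=0$, which contradicts $\eps>0$.
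\end{proof}

Together, the two lemmas give a weighted Poincar\'e inequality of the type in \cite{MS,GS}, for a kernel with finite total rate.

\begin{proposition}\label{prop:weighted}
Let $\nu>0$. There is a kernel $\hat k\le C\hat B$ with $\int\hat k\,d\sigma\le C(1+|u|^2)$ such that
$$
\|g\jp v\|^2\le C\big(Q_{\hat k}(g)+|\Pi g|^2\big)
$$
for every family $g$ for which the left side is finite.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:tail} with $a=2$ to $(g_i,g_j)$ and average over $i,j$. Fix $r$ so large that the last term is at most $\frac14\|g\jp v\|^2$, and let $R=8r$. On $\{|v|\le R\}$ use \eqref{local} with $\eps=1/(4+4R^2)$. The assertion follows with $\hat k=B_L+|u|^2k_r$.
\end{proof}

\section{Poincar\'e Inequalities for $D_N$}\label{sec4}

\subsection{Revealing One Particle}
Let $F\in L^2(\mu_n)$ have mean zero, and let $\E$ denote expectation under $\mu_n$. Put $g_i=\E[F\,|\,v_i]$ and $G_{ij}=\E[F\,|\,v_i,v_j]$. By \eqref{weights},
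\begin{equation}\label{alphas}
\begin{split}
\alpha_1&:=\av_i\int g_i^2m_1=\Var F-\av_i\E\big[w_i\Var(F\,|\,v_i)\big],\\
\alpha_2&:=\av_{i\ne j}\int G_{ij}^2m_2=\Var F-\av_{i\ne j}\E\big[w_{ij}\Var(F\,|\,v_i,v_j)\big].
\end{split}
\end{equation}

\begin{proposition}\label{prop:step}
Let $\eps>0$ be small, $r=1/\eps$ and $R\ge8r$. Let $L$ and $A$ be as in Lemma \ref{lem:local}; the choice $A=1/\Lambda_s$ is allowed when $F$ is symmetric. There are $n_0$ and $K$, independent of $F$ and $n$, such that for $n\ge n_0$,
$$
\alpha_1\le\cE_k(F)+K(\alpha_2-2\alpha_1),\qquad k=(1+C\eps)\frac A4B_L+Ck_r\I_{\{|u|\ge R/2\}}.
$$
Here $C$ does not depend on $\eps$ or $R$.
\end{proposition}

\begin{proof}
(a) Let $L'\ge L$ and $h_i=g_i\I_{\{|v|\le L'\}}$. We have $\int g_im_1^0=0$ for each $i$. If $\varphi$ lies in the span of $1,v,|v|^2$, then $\sum_i\varphi(v_i)$ is constant on $\Sigma_n$, and so $\av_i\int g_i\varphi\,m_1^0=0$. By the Cauchy--Schwarz inequality,
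$$
\Big|\int h_i\varphi M-\int g_i\varphi\,m_1^0\Big|^2\le\int g_i^2m_1\cdot\int\varphi^2\frac{(M\I_{\{|v|\le L'\}}-m_1^0)^2}{m_1}.
$$
By Lemma \ref{lem:marg}(1), the last factor tends to $\int_{\{|v|>L'\}}\varphi^2M$. Taking first $L'$ and then $n$ large, we get $L|\Pi h|^2\le\eps\alpha_1$.

Apply \eqref{local} to $h$. On the support of $B_L$ all four velocities have length at most $L$, so there $h$ agrees with $g$. The ratios $m_k/M^{\otimes k}$ tend to $1$ uniformly on bounded sets. The terms with $i=j$ in $Q_{B_L}(h)$ contribute at most $C_L\|h\|^2/n$. Adding Lemma \ref{lem:tail} with $a=0$, we obtain for large $n$
\begin{equation}\label{stepa}
\alpha_1\le\av_{i\ne j}\int k^0\big(\Delta(g_i\oplus g_j)\big)^2m_2+C\eps\alpha_1,
\end{equation}
where $k^0=(1+\eps)\frac A4B_L+Ck_r\I_{\{|u|\ge R/2\}}$. Note that $\int k^0d\sigma$ is bounded, independently of $n$.

(b) Put $R_{ij}=G_{ij}-g_i\oplus g_j$. By \eqref{weights}, $\av_{j:\,j\ne i}\E[w_{ij}G_{ij}g_i]=\E[w_iFg_i]=\int g_i^2m_1$. Hence
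$$
\av_{i\ne j}\int R_{ij}^2m_2=\alpha_2-2\alpha_1+2\av_{i\ne j}\int(g_i\otimes g_j)\,m_2 .
$$
The numbers $x_i=\int g_im_1=\E[w_iF]$ have sum zero, so $\av_{i\ne j}x_ix_j\le0$. By Lemma \ref{lem:marg}(3), $m_2/(m_1\otimes m_1)\to1$ in $L^2(m_1\otimes m_1)$. Therefore, uniformly in $F$,
\begin{equation}\label{stepb}
\av_{i\ne j}\int R_{ij}^2m_2\le\alpha_2-2\alpha_1+o(1)\alpha_1 .
\end{equation}

(c) A collision between $i$ and $j$ does not change the conditional law of the other particles. Thus $\Delta G_{ij}=\E[\Delta_{ij}F\,|\,v_i,v_j]$. By Jensen's inequality and \eqref{weights}, the first term on the right of \eqref{stepa} is at most
$$
(1+\eps)\frac{n-1}{n-3}\cE_{k^0}(F)+4(1+\eps^{-1})\Big(\sup\int k^0d\sigma\Big)\av_{i\ne j}\int R_{ij}^2m_2 .
$$
Insert \eqref{stepb}, take $n$ large, and move the small multiples of $\alpha_1$ to the left.
\end{proof}

\subsection{Lower Bounds for the Gap}
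Assume $\kappa\ge0$. Choose $\beta=1$ if $\gamma>0$ and $\beta=0$ if $\gamma\le0$. Since $-2<-\nu\le\gamma\le2$,
$$
p:=\beta-\gamma/2\in[0,1).
$$
The purpose of the weights is to make $p$ nonnegative, so that cold subsystems cause no loss.

Let $N>n_0$ and $F\in L^2(\mu_N)$. Define
$$
U_n=\av_{|S|=n}\E\big[T_S^\beta\Var_SF\big],\qquad y_n=U_n-U_{n-1}.
$$
Then $U_N=\Var F$, and $y_n\ge0$ by \eqref{alphas}. For $|S|=n>n_0$, apply Proposition \ref{prop:step} to $F-\E[F\,|\,V_{S^c}]$, viewed as a function of the normalized velocities in $S$. This function is symmetric if $F$ is. Multiply by $T_S^\beta$ and average. By \eqref{alphas}, $\alpha_1$ becomes $y_n$ and $\alpha_2$ becomes $y_n+y_{n-1}$. Thus
\begin{equation}\label{rec}
y_n\le\av_{i\ne j}\E\int\Big(\av_{S\ni i,j,\ |S|=n}T_S^\beta k^S\Big)(\Delta_{ij}F)^2d\sigma+K(y_{n-1}-y_n),
\end{equation}
where $k^S$ is $k$ evaluated at the normalized velocities of $i$ and $j$.

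Normalization multiplies $B$ by $T_S^{-\gamma/2}$. On the support of the normalized $B_L$, the formula for $z_2$ gives $T_S\le(1+\eps)T_{S\setminus\{i,j\}}$ if $n_0$ is large. By Jensen's inequality and \eqref{temp},
$$
\av_{S\ni i,j,\ |S|=n}T^p_{S\setminus\{i,j\}}\le T^p_{[N]\setminus\{i,j\}}\le1+\eps .
$$
For the other part of $k$, \eqref{kick} gives $k_r\I_{\{|u|\ge R/2\}}\le Cr^\nu R^{-\kappa}B$, and \eqref{temp} gives $T_S\le2N/n$. Consequently,
$$
\av_{S\ni i,j,\ |S|=n}T_S^\beta k^S\le\Big[(1+C\eps)\frac A4+Cr^\nu R^{-\kappa}\Big(\frac Nn\Big)^p\Big]B .
$$

Now sum \eqref{rec} over $n_0<n\le N$. The last terms telescope to $K(y_{n_0}-y_N)\le KU_{n_0}$. Proposition \ref{prop:fixed}, \eqref{comp} and the same scaling give $U_{n_0}\le C_{n_0}N^p\cE_B(F)$. Since $\sum_{n\le N}(N/n)^p\le CN$, we arrive at
\begin{equation}\label{gapmain}
\Var_{\mu_N}(F)\le\Big[(1+C\eps)A+C\eps^{-\nu}R^{-\kappa}+C_{\eps,R}N^{p-1}\Big]D_N(F,F).
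\end{equation}

\subsection{Optimality and Proof of Theorem \ref{thm1}}

\begin{proposition}\label{prop:upper}
For every $\kappa$ we have $\limsup\lambda_N^s\le\Lambda_s$ and $\limsup\lambda_N\le\Lambda_t$. Moreover, $\lambda_N^s\le CN^{\kappa/2}$ and $\rho_N^s\le CN^{\kappa/2-1}$.
\end{proposition}

\begin{proof}
Since $\gamma>-d$, bounded Lipschitz functions have finite energy by \eqref{levy}. So all these constants are finite, and only large $N$ matter. We take $\beta=0$.

Let $\|g\|_{L^2(M)}=1$, $\Pi^sg=0$ and $Q^s_B(g)<\infty$, and put $F=\sum_ig(v_i)$. By Lemma \ref{lem:marg}(1) and dominated convergence, $D_N(F,F)/N\to Q^s_B(g)$. By Lemma \ref{lem:marg}(3) and $\Pi^sg=0$, the covariance of $g(v_1)$ and $g(v_2)$ is $o(1/N)$. Hence $\Var(F)/N\to1$, which proves the first assertion. The second follows in the same way with $F=g(v_1)$.

Next let $t=\frac23d(N-1)$, $\varphi(v)=\min\{1,(|v|^2-t)_+\}$ and $F=\sum_i\varphi(v_i)$. At most one summand is nonzero. Put $\pi_N=\mu_N(|v_1|^2>t)$. By \eqref{marg}, $\pi_N\le Ce^{-cN}$ and $\mu_N(|v_1|^2>t+1)\ge c\pi_N$. Thus $\mu_N(F^2)\ge cN\pi_N$, and $F$ vanishes outside a set of measure $N\pi_N$. It follows that
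$$
\Var_{\mu_N}(F)\ge cN\pi_N,\qquad\Ent_{\mu_N}(F^2)\ge\mu_N(F^2)\log\frac1{N\pi_N}\ge cN^2\pi_N .
$$
Conservation of energy gives $\big||v'|^2-|v|^2\big|\le\ell(2|v_*|+\ell)$. Hence $(\varphi'-\varphi)^2\le C\jp{v_*}^2\min(1,\ell^2)$. If $|v|^2>t$, then $|v_*|^2\le t/2$ on the support of $m_2$, so $|u|\asymp\sqrt N$. By reversal, \eqref{levy} and Lemma \ref{lem:marg}(2),
$$
D_N(F,F)\le2N\int_{\{|v|^2>t\}}B(\varphi'-\varphi)^2m_2\le CN^{1+\kappa/2}\pi_N .
$$
The remaining two assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The upper bounds are in Proposition \ref{prop:upper}.

Let $\kappa\ge0$. Use \eqref{gapmain} with fixed $\eps,R$ and with $A=L$. For $N\le n_0$ use Proposition \ref{prop:fixed} and \eqref{comp}. This gives $\inf_N\lambda_N>0$. In particular $\Lambda_s,\Lambda_t>0$, by Proposition \ref{prop:upper}.

If $\kappa<0$, then $B\ge(2dN)^{\kappa/2}|u|^{-\nu}b$ on $\Sigma_N$. The lower bound thus follows from the case $\kappa=0$.

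Finally let $\kappa>0$. In \eqref{gapmain} we may now take $A=1/\min(\Lambda_s,\Lambda_t)$, or $A=1/\Lambda_s$ for symmetric $F$. Letting $N\to\infty$, then $R\to\infty$, and then $\eps\to0$ proves (2).
\end{proof}

\section{Logarithmic Sobolev Inequalities for $D_N$}\label{sec5}

In this section $\nu>0$, $\beta=0$ and $f=F^2$. Our aim is the defective inequality
\begin{equation}\label{defective}
\Ent_{\mu_N}(F^2)\le CN\cE(F)+C\mu_N(F^2).
\end{equation}
Replacing $F$ by $(|F|\wedge j)\vee j^{-1}$ does not increase $\cE$. So in proving upper bounds for $\Ent(F^2)$ we may assume that $F$ lies between two positive constants and that $\mu_N(f)=1$. We call such $F$ \emph{admissible}. All entropies below are finite for admissible $F$.

For a set $S$ of particles, let $\cE^S(F)$ be defined like $\cE(F)$, with the average taken over the pairs in $S$. Then $\av_{|S|=n}\cE^S=\cE$. Normalizing the velocities in $S$ multiplies $\hat B$ by a factor at most $\max(1,T_S^{-1})$. For a triple $S\ni i,j$ we have $T_S\ge|v_i-v_j|^2/(6d)$. Hence the two bounds in \eqref{fixed}, applied conditionally, give for every $F$ and $\tau>0$
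\begin{align}
\E\big[\I_{\{T_S\ge\tau\}}\Ent_Sf\big]&\le C_{|S|,\tau}\,\cE^S(F),\label{warm}\\
\av_{|S|=3}\E\Ent_Sf&\le C\big(\cE(F)+\E[(1+Z)f]\big)\le C\big(\cE(F)+\E f\big).\label{triple}
\end{align}
The last step uses \eqref{hardy}.

\subsection{Fast Particles and Clusters}

\begin{lemma}\label{lem:fast}
If $\mu_n(f)=1$, then for all $t>0$,
$$
\Theta(t):=\av_i\int_{\{|v_i|^2>t\}}|v_i|^2f\,d\mu_n\le C\big(\cE(F)+e^{-ct}\big).
$$
\end{lemma}

\begin{proof}
Let $s=2\sqrt d$ and $r\ge s$, and let $t$ be large in terms of $r$. Apply \eqref{lyap} with $k=|u|^2k_r\le Cr^\nu\hat B$ and $U=\{|v_i|^2>t,\ |v_j|\le s\}$, and average over $i\ne j$. For each $i$, at least three quarters of the indices $j\ne i$ satisfy $|v_j|\le s$. So the left side is at least $c\,\Theta(t)$.

If $V^{ij,\sigma}\in U$ and $k\ne0$, then $|v_j|\le s+2r$. By conservation of energy, $|v_i|^2>t-(s+2r)^2$, and so $|u|\le2|v_i|$. By \eqref{kick},
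$$
\Theta(t)\le Cr^\nu\cE(F)+Cr^{-1}\Theta\big(t-(s+2r)^2\big).
$$
Fix $r$ with $C/r\le1/2$, iterate, and use $\Theta\le d$.
\end{proof}

Fix $\tau\in(0,1/2)$ such that $\frac14\log\frac1{2\tau}\ge2C_0+1$, where $C_0$ is the constant in \eqref{hardy}. Let $\cC\subset\Sigma_n$ be the set of configurations in which at least half of the pairs satisfy $|v_i-v_j|\le\tau$.

\begin{lemma}\label{lem:cold}
There is $\chi:\Sigma_n\to[0,1]$, equal to $1$ on $\cC$, such that whenever $\mu_n(f)=1$,
$$
\cE(\chi F)+\mu_n\big((1+Z)\chi^2f\big)\le C\big(\cE(F)+n^{-2}\big).
$$
\end{lemma}

\begin{proof}
Let
$$
Y=\av_{i\ne j}\min\big\{1,(2-|v_i-v_j|/\tau)_+\big\},\qquad\chi=\min\{1,(4Y-1)_+\}.
$$
A collision affects a fraction $O(1/n)$ of the pairs, so $|\Delta_{ij}\chi|\le C\min(1,\ell)/n$. By \eqref{levy}, $\int\hat B\min(1,\ell^2)\,d\sigma\le C|u|^2$, and the average of $|u|^2$ over all pairs is $2d$. Hence $\cE(\chi F)\le2\cE(F)+Cn^{-2}$.

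Where $\chi>0$ we have $Y>1/4$, and so $Z\ge2C_0+1$. Apply \eqref{hardy} to $\chi F$ and absorb its last term into the left side.
\end{proof}

\subsection{Conditional Entropies}
Let $F$ be admissible on $\Sigma_N$, and let $\E_f$ denote expectation under $f\mu_N$. For $i\in S$ and $|S|\ge3$, let $p_{i,S}$ be the conditional Lebesgue density of $v_i$ given $V_{S^c}$ under $f\mu_N$. Define
$$
H_n=\av_{|S|=n}\E\Ent_Sf,\qquad\eta_n=\av_{|S|=n,\ i\in S}\E_f\log p_{i,S}(v_i).
$$
For $n\ge4$ put $h_n=H_n-H_{n-1}\ge0$ and $I_n=\eta_{n-1}-\eta_n$. Then $I_n$ is the conditional mutual information of $v_i$ and $v_j$ given $V_{S^c}$, averaged over $|S|=n$ and $i\ne j\in S$. In particular $I_n\ge0$.

\begin{lemma}\label{lem:crude}
$(1)$ For every $N\ge3$ and $F\in L^2(\mu_N)$,
$$
\Ent_{\mu_N}(F^2)\le CN\big(\cE(F)+\mu_N(F^2)\big).
$$
$(2)$ If $F$ is admissible and $4\le n_0<N$, then
$$
\sum_{n_0<n\le N}I_n\log n\le C\big(1+\cE(F)\big)\log n_0+\frac C{n_0}\Ent_{\mu_N}(f).
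$$
\end{lemma}

\begin{proof}
We may assume in both parts that $F$ is admissible. Put $q_n=d(n-2)/2-1$ and $t_n=\av_{|S|=n}\E_f\log T_S$. Then $t_n\le0$ and $t_N=0$. By \eqref{marg}, the conditional density of $v_i$ under $\mu_N$ is
$$
m_{i,S}(v_i)=c_{1,n}T_S^{-d/2}\Big(\frac{n-2}{n-1}\cdot\frac{T_{S\setminus\{i\}}}{T_S}\Big)^{q_n},\qquad n=|S|.
$$
The chain rule gives $h_n=\av\E_f\log(p_{i,S}/m_{i,S})$. With $\eta_*=-\frac d2\log(2\pi e)$, Lemma \ref{lem:marg}(1) yields
\begin{equation}\label{chain}
h_n=\eta_n-\eta_*+\frac d2t_n+q_n(t_n-t_{n-1})+O(1/n),\qquad n\ge4 .
\end{equation}
For triples, $m_{i,S}\le CT_S^{-d/2}$, and taking marginals decreases relative entropy. So $\eta_3\le H_3+C-\frac d2t_3$. By \eqref{triple} and \eqref{hardy},
\begin{equation}\label{three}
\max\{H_3,\,-t_3,\,\eta_3\}\le C\big(1+\cE(F)\big).
\end{equation}

(1) We have $\frac d2t_n+q_n(t_n-t_{n-1})=q_{n+1}t_n-q_nt_{n-1}$ and $\eta_n\le\eta_3$. Summing \eqref{chain} gives
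$$
\Ent_{\mu_N}(f)=H_N\le H_3+(N-3)\eta_3-q_4t_3+CN,
$$
and (1) follows from \eqref{three}.

(2) Let $\psi(x)=x-1-\log x$. By \eqref{temp}, $-t_n=\av_{|S|=n}\E_f\psi(T_S)$. For $n<N$, the law of $T_S$ under $\mu_N$ is a beta law with parameters $a=d(n-1)/2$ and $d(N-n)/2$, rescaled to have mean one. Its product with an independent gamma variable of mean one and shape $d(N-1)/2$ is a gamma variable of mean one and shape $a$. Since $e^{a\psi/2}$ is convex, Jensen's inequality and Laplace's method give
$$
\E e^{a\psi(T_S)/2}\le\frac{\int_0^\infty e^{-a\psi(x)/2}\,dx/x}{\int_0^\infty e^{-a\psi(x)}\,dx/x}\le C.
$$
The entropy inequality $\E_f\xi\le\Ent(f)+\log\E e^\xi$ now shows that $-t_n\le C(1+\Ent(f))/n$.

By \eqref{temp} and concavity, $t_n\ge t_{n-1}$. Also $\eta_N\ge\eta_*$, since $\av_i|v_i|^2\le d$ and the Gaussian maximizes differential entropy. So \eqref{chain} implies
$$
0\le\eta_n-\eta_N\le h_n+C\big(1+\Ent(f)\big)/n .
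$$
Summation by parts gives
$$
\sum_{n_0<n\le N}I_n\log n\le(\eta_{n_0}-\eta_N)\log(n_0+1)+\sum_{n_0<n<N}\frac{\eta_n-\eta_N}n .
$$
We conclude using $\eta_{n_0}\le\eta_3$, \eqref{three} and $\sum h_n\le\Ent(f)$.
\end{proof}

\subsection{The Entropy of One Particle}
Let $F$ be admissible on $\Sigma_n$. Denote by $p_i$ and $p_{ij}$ the Lebesgue densities of $v_i$ and $(v_i,v_j)$ under $f\mu_n$. Put
$$
I=\av_{i\ne j}\int p_{ij}\log\frac{p_{ij}}{p_i\otimes p_j},\qquad\mathscr D=\cE(F)+I\log n+n^{-2}.
$$

\begin{lemma}\label{lem:hell}
For $n\ge4$,
$$
W:=\av_i\int\big(\sqrt{p_i}-\sqrt M\big)^2\jp v^2\le C\mathscr D .
$$
\end{lemma}

\begin{proof}
(a) We first show that
\begin{equation}\label{quad}
W\le C\big(\mathscr D+W^2+W/n\big).
\end{equation}
Let $\hat k$ be the kernel of Proposition \ref{prop:weighted}. We have $\sqrt{p_{ij}}=\sqrt{m_2}\,\E[F^2\,|\,v_i,v_j]^{1/2}$. So the triangle inequality in the conditional $L^2$ space gives
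$$
\av_{i\ne j}\int\hat k\big(\Delta\sqrt{p_{ij}}\big)^2\le\cE_{\hat k}(F)\le C\cE(F).
$$
The squared Hellinger distance is at most the relative entropy. Splitting according to whether $\max(|v|^2,|v_*|^2)\le t$, we get for $t\ge1$
$$
\av_{i\ne j}\int(1+|u|^2)\big(\sqrt{p_{ij}}-\sqrt{p_i\otimes p_j}\big)^2\le C\big(tI+\Theta(t)\big).
$$
By Lemma \ref{lem:fast}, the right side is at most $C\mathscr D$ when $t$ is a large multiple of $\log n$. Therefore
\begin{equation}\label{prod}
\av_{i\ne j}\int\hat k\big(\Delta\sqrt{p_i\otimes p_j}\big)^2\le C\mathscr D .
\end{equation}

Write $\sqrt{p_i}=\sqrt M(1+g_i)$, so that $W=\|g\jp v\|^2$. Since $\Delta\sqrt{MM_*}=0$,
$$
\Delta\sqrt{p_i\otimes p_j}=\sqrt{MM_*}\,\big[\Delta(g_i\oplus g_j)+\Delta(g_i\otimes g_j)\big].
$$
As $\int\hat k\,d\sigma\le C\jp v^2\jp{v_*}^2$, we have $\av_{i\ne j}\int\hat k(\Delta(g_i\otimes g_j))^2MM_*\le CW^2$. For the same reason, the terms with $i=j$ in $Q_{\hat k}(g)$ contribute at most $CW/n$. So \eqref{prod} gives
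$$
Q_{\hat k}(g)\le C\big(\mathscr D+W^2+W/n\big).
$$

Let $x_i=\int g_iM$ and $\tilde g_i=g_i-x_i$. Then $x_i\in[-1,0]$, and $\int p_i=1$ gives $\int g_i^2M=-2x_i$. Hence $\int\tilde g_i^2M=-2x_i-x_i^2\ge x_i^2$, and so $W\le C\|\tilde g\jp v\|^2$. The conservation laws read
$$
\av_i\int p_i\,v=0,\qquad\av_i\int p_i(|v|^2-d)=-d/n .
$$
Inserting $p_i=M(1+2g_i+g_i^2)$, we find $|\Pi\tilde g|\le C(W+1/n)$. Since $Q_{\hat k}(\tilde g)=Q_{\hat k}(g)$, Proposition \ref{prop:weighted} applied to $\tilde g$ proves \eqref{quad}.

(b) We always have $W\le C$. In view of \eqref{quad}, it remains to prove that $W\to0$ along every sequence $(n,F)$ for which $\mathscr D\to0$. Along such a sequence $n\to\infty$. Put $\bar p=\av_ip_i$.

By the Cauchy--Schwarz inequality and \eqref{pair},
$$
\av_{i\ne j}\int|\Delta p_{ij}|\le C\delta^{-1}\cE(F)^{1/2}+C\cE(F)+C\delta^{1/2}
$$
for every small $\delta$. Together with Pinsker's inequality, this gives $\av_{i\ne j}\int|\Delta(p_i\otimes p_j)|\to0$. For any $G$, the function $\int G(v',v_*')\,d\sigma$ is symmetric in $(v,v_*)$, so its two marginals agree. Thus $\|p_i-p_j\|_{L^1}\le2\int|\Delta(p_i\otimes p_j)|$, and we obtain
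\begin{equation}\label{qual}
\av_i\|p_i-\bar p\|_{L^1}\to0,\qquad\int|\Delta(\bar p\otimes\bar p)|\to0 .
\end{equation}

We claim that the densities $\bar p$ form a relatively compact set in $L^1(\R^d)$. Indeed, $\bar p$ is the average of $p_{i,S}$ over triples $S$, over $i\in S$, and over the law of $V_{S^c}$ under $f\mu_n$. Let $\eps>0$. By \eqref{pair} and Markov's inequality there is $L$ such that, outside an event of probability $\eps$, we have $1/L\le T_S\le L$ and $|\bar v_S|\le L$, and the square root of the normalized conditional density on $\Sigma_3$ has energy at most $L$. By Proposition \ref{prop:fixed}, the corresponding $p_{i,S}$ lie in a compact subset of $L^1$ that depends only on $L$. The closed convex hull of this set and $0$ is compact, and $\bar p$ is within $\eps$ of it. The claim follows.

By \eqref{qual}, every limit point $p$ satisfies $pp_*=p'p_*'$ almost everywhere. By Lemma \ref{lem:fast}, it has mass $1$, mean $0$ and second moment $d$. By Boltzmann's theorem (see \cite{Vil1}), a probability density with finite second moment satisfying this equation is a Maxwellian. So $p=M$. Hence $\av_i\|p_i-M\|_{L^1}\to0$, and one more use of Lemma \ref{lem:fast} gives $W\to0$.
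\end{proof}

Let $\Psi(x)=x\log x-x+1\ge0$.

\begin{proposition}\label{prop:entstep}
For all large $n$ and all admissible $F$ on $\Sigma_n$,
$$
\av_i\int p_i\log\frac{p_i}{m_1}\le C\big(\cE(F)+I\log n+n^{-2}\big).
$$
\end{proposition}

\begin{proof}
(a) We first control the large values of $p_i$. Put $\xi_i=\log_+p_i(v_i)$ and $\eps_i=\int_{\{p_i>1\}}p_i\le1$. Since $M\le1/4$, we have $\av_i\eps_i\le4W$. For a triple $S\ni i$,
$$
\E\big[e^{\xi_i}\,|\,V_{S^c}\big]\le1+CT_S^{-d/2}\eps_i .
$$
So for every bounded $\tilde f\ge0$ the entropy inequality gives
\begin{equation}\label{dv}
\E[\xi_i\tilde f\,|\,V_{S^c}]\le\Ent_S\tilde f+\E[\tilde f\,|\,V_{S^c}]\log\big(1+CT_S^{-d/2}\eps_i\big).
\end{equation}

Outside $\cC$, for $n\ge8$ and each $i$, at least a quarter of the triples $S\ni i$ have $T_S\ge\tau^2/(6d)$. Take $\tilde f=f$ in \eqref{dv}, multiply by the indicator of this temperature condition, and average. By \eqref{warm},
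$$
\av_i\E\big[\xi_if\I_{\cC^c}\big]\le C\big(\cE(F)+W\big).
$$
Next take $\tilde f=\chi^2f$ in \eqref{dv}. By \eqref{triple},
$$
\av_i\E\big[\xi_if\I_{\cC}\big]\le C\big(\cE(\chi F)+\E[(1+Z)\chi^2f]\big).
$$
With Lemmas \ref{lem:cold} and \ref{lem:hell}, these two bounds give
\begin{equation}\label{large}
\av_i\int p_i\log_+p_i\le C\mathscr D .
\end{equation}

(b) Let $z_*=\tau^2/(16d)$, and suppose that $z:=z_1(v_i)<z_*$. Then $|v_i|^2>d(n-1)/2$, so this occurs for at most one index $i$. Moreover $T_{[n]\setminus\{i\}}\le2z$. By Markov's inequality, three quarters of the pairs not containing $i$, and so half of all pairs, satisfy $|u|^2\le16dz\le\tau^2$. Hence $V\in\cC$ and $\log(1/z)\le C(1+Z)$. By Lemma \ref{lem:cold},
\begin{equation}\label{edge}
n\av_i\int_{\{z_1<z_*\}}p_i\log\frac1{z_1}\le C\int_\cC(1+Z)f\,d\mu_n\le C\mathscr D .
\end{equation}

(c) The quantity to be estimated is $\av_i\int\Psi(p_i/m_1)\,m_1$. By \eqref{marg},
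$$
\log_+(1/m_1)\le C+Cn\log(1/z_1),
$$
and this is at most $C\jp v^2$ on $\{z_1\ge z_*\}$. Since $\Psi(x)\le C(\sqrt x-1)^2(1+\log_+x)$ and $m_1\le C$, on that set
$$
\Psi(p_i/m_1)\,m_1\le C\big(\sqrt{p_i}-\sqrt{m_1}\big)^2\jp v^2+Cp_i\log_+p_i .
$$
On $\{z_1<z_*\}$, which has $m_1$-measure at most $Ce^{-cn}$, we use
$$
\Psi(p_i/m_1)\,m_1\le m_1+p_i\log_+p_i+Cn\,p_i\log(1/z_1).
$$
The assertion follows from Lemma \ref{lem:marg}(1), Lemma \ref{lem:hell}, \eqref{large} and \eqref{edge}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Let $n_0$ be a large integer, to be fixed below. For $N\le n_0$, \eqref{defective} follows from Proposition \ref{prop:fixed}. So let $N>n_0$, and let $F$ be admissible.

Remove the particles one by one in a uniformly random order independent of $V$. Let $[N]=S_N\supset S_{N-1}\supset\cdots$ be the sets of remaining particles. From now on $\E$ includes the average over this order. The $\sigma$-fields $\mathscr F_n=\sigma(S_N,\dots,S_n,V_{S_n^c})$ increase as $n$ decreases, and $T_{S_n}$ is $\mathscr F_n$-measurable.

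Put $\tau_1=\tau^2/(8d)$. Let $\Omega$ be the event that $T_{S_n}<\tau_1$ for some $n\ge n_0$. On $\Omega$, let $n_*$ be the largest such $n$; outside $\Omega$, let $n_*=n_0$. Then $n_*$ is a stopping time. With $X_n=\Ent_{S_n}f$,
\begin{equation}\label{stop}
\Ent_{\mu_N}(f)=\sum_{n_0<n\le N}\E\Big[\I_{\{n>n_*\}}\big(X_n-\E[X_{n-1}\,|\,\mathscr F_n]\big)\Big]+\E X_{n_*}.
\end{equation}

(a) By the chain rule, $X_n-\E[X_{n-1}\,|\,\mathscr F_n]$ equals $\E[f\,|\,\mathscr F_n]$ times the left side of Proposition \ref{prop:entstep}, computed for the normalized conditional density on $\Sigma_n$. On $\{n>n_*\}$ we have $T_{S_n}\ge\tau_1$, so normalization increases the energy by at most the factor $1/\tau_1$. It does not change mutual information. By Proposition \ref{prop:entstep} and Lemma \ref{lem:crude}(2), the sum in \eqref{stop} is at most
$$
C\sum_{n_0<n\le N}\big(\cE(F)+I_n\log n+n^{-2}\big)\le C_{n_0}\big(N\cE(F)+1\big)+\frac C{n_0}\Ent_{\mu_N}(f).
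$$

(b) By \eqref{warm}, $\E[X_{n_*}\I_{\Omega^c}]\le C_{n_0}\cE(F)$. Since $X_n\le\E[\Psi(f)\,|\,\mathscr F_n]$ and $\Omega\cap\{n_*=n\}\in\mathscr F_n$,
$$
\E[X_{n_*}\I_\Omega]\le\int\Psi(f)\,\mathds P(\Omega\,|\,V)\,d\mu_N .
$$
Fix $V\notin\cC$, and let $Y_n$ be the fraction of pairs in $S_n$ with $|v_i-v_j|>\tau$. Then $Y_N>1/2$ and $T_{S_n}\ge\tau^2Y_n/(2d)$. As $n$ decreases, $Y_n$ is a martingale with increments $O(1/n)$. On $\Omega$ it falls below $1/4$ at some $n\ge n_0$. So Doob's inequality gives $\mathds P(\Omega\,|\,V)\le C/n_0$. As $\mu_N(\Psi(f))=\Ent_{\mu_N}(f)$,
$$
\E[X_{n_*}\I_\Omega]\le\frac C{n_0}\Ent_{\mu_N}(f)+\int_\cC\Psi(f)\,d\mu_N .
$$

(c) We have $\chi=1$ on $\cC$ and $\mu_N(\chi^2f)\le1$. Hence
$$
\int_\cC\Psi(f)\,d\mu_N\le\mu_N\big(\Psi(\chi^2f)\big)\le1+\Ent_{\mu_N}(\chi^2f).
$$
By Lemma \ref{lem:crude}(1) applied to $\chi F$ and by Lemma \ref{lem:cold}, the right side is at most $C(1+N\cE(F))$.

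Combining (a), (b) and (c), we get
$$
\Ent_{\mu_N}(f)\le C_{n_0}\big(N\cE(F)+1\big)+\frac C{n_0}\Ent_{\mu_N}(f),
$$
where $C$ is independent of $n_0$. Choosing $n_0\ge2C$ proves \eqref{defective}.

Finally, apply \eqref{defective} to $F-\mu_N(F)$. By \eqref{rot}, \eqref{comp} and Theorem \ref{thm1}(1),
\begin{align*}
\Ent_{\mu_N}(F^2)&\le CN\cE(F)+C\Var_{\mu_N}(F)\\
&\le C\big(N^{(2-\kappa)_+/2}+N^{(-\kappa)_+/2}\big)D_N(F,F).
\end{align*}
This is the lower bound for $\rho_N$. The upper bound for $\rho_N^s$ follows from Proposition \ref{prop:upper} and the standard inequality $2\rho^s_N\le\lambda_N^s$. \qed

\end{document}
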